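# Free subgroups of hyperbolic groups with undecidable membership problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a small cancellation hyperbolic group with a free subgroup of rank two whose membership problem is undecidable. In the earlier examples of undecidable membership in hyperbolic groups, which go back to Rips, the subgroup is not finitely presentable. We also compute the distortion of our subgroups. This answers Mitra's 1998 question, which asks for hyperbolic subgroups with distortion $e^{f(n)}$, for every strictly increasing $f$ that satisfies a mild computability condition. The construction resembles the fuelled two-branch machine simulation that Campbell introduced for cycle rewriting.

## 1. Introduction

Let $H\le G$ be finitely generated groups. The *membership problem* asks whether a given word in the generators of $G$ represents an element of $H$. The *distortion* of $H$ is
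$$\operatorname{Dist}_H^G(n)=\max\{|g|_H : g\in H,\ |g|_G\le n\}.$$
Write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some constant $C$, and $f\simeq g$ if $f\preceq g\preceq f$. If $G$ has solvable word problem, then membership is decidable exactly when the distortion has a computable upper bound.

### Previous results

Rips [Ri] constructed hyperbolic groups with finitely generated subgroups whose membership problem is undecidable. These subgroups are not finitely presentable. To our knowledge it has remained open whether a finitely presented subgroup of a hyperbolic group can have undecidable membership problem.

Mitra [Mi] constructed free subgroups of hyperbolic groups with distortion beyond every iterated exponential. Brady, Dison and Riley [BDR] obtained distortion exceeding any given primitive recursive function. They noted that they knew of no finitely presented subgroup of a hyperbolic group with greater distortion.

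More is known for ambient groups that are not hyperbolic. Bridson [Br] found finitely presented subgroups of right-angled Artin groups with undecidable membership problem, and Kazachkov [Ka] recently found free ones.

Mitra [Mi, §2] asked:

> Given any increasing function $f:\mathbb N\to\mathbb N$ does there exist a hyperbolic subgroup $H$ of a hyperbolic group $G$ such that the distortion of $H$ is of the order of $e^{f(n)}$?

The best results are due to Dani and Riley.

- In [DR1] they realize $\exp^k(n^{p/q})$, for integers $k\ge1$ and $p>q>0$, and the Ackermann functions. The subgroup may be any non-elementary torsion-free hyperbolic group.
- In [DR2] they realize $2^{T(n)^3}$, where $T(n)\ge n$ is the time function of a nondeterministic Turing machine and $T^3$ is superadditive. These subgroups are not finitely presentable, so they do not address Mitra's question.

### New results

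**Theorem A.** *There is a finitely presented $C'(1/12)$ small cancellation group $G$ with a free subgroup $H$ of rank two whose membership problem is undecidable. In particular, $G$ is hyperbolic and $\operatorname{Dist}_H^G$ has no computable upper bound.*

By [Wi2, Ag], $G$ is virtually special, and hence residually finite and linear.

A *gauge* is a partial function $p:\Sigma^*\to\mathbb N$, where $\Sigma$ is a finite alphabet, such that $p(w)\ge|w|$. Put
$$p^*(n)=\max\big(\{n\}\cup\{p(w): w\in\operatorname{dom}p,\ |w|\le n\}\big).$$
A deterministic one-tape Turing machine *computes* $p$ if it halts exactly on $\operatorname{dom}p$ and outputs $p(w)$ in unary. Resource bounds refer only to inputs in the domain. Call $p$ *feasible* if some machine computes it in space $O(p(w)+1)$ and time $O(2^{p(w)})$.

**Theorem B.** *Let $p$ be a feasible gauge and let $\Gamma$ be any non-elementary hyperbolic group. Then $\Gamma$ embeds in a hyperbolic group $G$ such that*
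$$\operatorname{Dist}_\Gamma^G(n)\simeq n\,e^{p^*(n)}$$
*and the membership problem for $\Gamma$ is Turing equivalent to $\operatorname{dom}p$. If $\Gamma=F_2$, then $G$ can be taken to be $C'(1/12)$.*

**Corollary C.** *Let $\Gamma$ be a non-elementary hyperbolic group. Each of the following is realized by an embedding of $\Gamma$ in a hyperbolic group.*

1. *A membership problem of any given computably enumerable Turing degree.*
2. *Distortion $\simeq e^{f(n)}$, for any strictly increasing $f:\mathbb N\to\mathbb N$ such that $1^n\mapsto f(n)$ is feasible.*
3. *Distortion $\simeq 2^{\varphi(n)}$, for any superadditive $\varphi$ that is within constant factors of $p^*$ for some gauge $p$ computable in space $O(p+1)$.*

Part 3 includes all the functions $2^{T(n)^3}$ of [DR2], now with free subgroups. It also includes $2^{n^\beta}$ for every real $\beta\ge1$ whose first $m$ binary digits are computable in space $O(2^{2^m})$. The hypothesis on $\Gamma$ is optimal, since virtually cyclic subgroups of hyperbolic groups are undistorted.

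There are only countably many pairs $(G,H)$, so Mitra's question needs some restriction on $f$. We do not characterize the possible functions exactly. However, a condition similar to ours is necessary, with exponential time in place of linear space.

**Proposition D.** *For every finitely generated subgroup $H$ of a hyperbolic group $G$, there is a gauge $p$, computable in time $2^{O(p+1)}$, such that $\max\{e^n,\operatorname{Dist}_H^G(n)\}\simeq e^{p^*(n)}$.*

### Method

Campbell [Ca] proved that confluence is undecidable for length-reducing rewriting of cyclic words. Dehn's algorithm is rewriting of this kind, and our construction parallels two of his ideas.

The first is *fuel*. A shrinking process can replay an arbitrarily long computation if its input carries material that pays for each step. The required amount is computed backwards from the end of the run. For us the fuel is a word in the generators of $H$.

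The second is to run *two tagged copies* of one deterministic machine and detect acceptance by whether they merge. Campbell's copies stay apart exactly on accepted inputs. Ours merge exactly on accepted inputs.

Padding relations with long words is due to Rips [Ri], and the use of words with no repeated two-letter subword is due to Wise [Wi1]. One-directional conjugation relations and several padding alphabets appear in [BR, DR1]. Lemma 4 is a version of Wise's "no missing shells" criterion [Wi3], which we prove directly. Sections 2–4 prove Theorem A.

## 2. The group

### Machines

A *two-stack machine* has disjoint finite nonempty alphabets $X$ and $Y$, a finite set $Q$ of states, a state $h\in Q$, and a finite set $I$ of instructions
$$\tau:\ (\alpha,\beta,q)\to(\alpha',\beta',q'),$$
where $\alpha,\alpha'\in X\cup\{\varepsilon\}$, $\beta,\beta'\in Y\cup\{\varepsilon\}$, $q,q'\in Q$ and $q\ne h$.

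A *configuration* is a triple $c=(u,v,q)\in X^*\times Y^*\times Q$. Its *size* is $|c|=|u|+|v|$. For all $u\in X^*$ and $v\in Y^*$, the instruction $\tau$ gives a *step*
$$(u\alpha,v\beta,q)\to(u\alpha',v\beta',q'),$$
which we say is *based at* $(u,v)$. We require that at most one instruction applies to each configuration.

A configuration is *accepted* if it reaches $c_*=(\varepsilon,\varepsilon,h)$ in zero or more steps. The machine is deterministic and $c_*$ has no successor. Hence, for any step $c\to c'$, the configuration $c$ is accepted if and only if $c'$ is.

Fix such a machine until the end of Section 5.

### Presentation

Put $K=128$. Let $U$ and $V$ be new disjoint alphabets, each of size $N$, where $N$ is large. The generators of $G$ are:

- the *fuel letters*, namely $a$, $b$ and the letters of $U\cup V$;
- a letter $t$ and the letters of $X\cup Y\cup I$;
- two letters $q_0,q_1$ for each $q\in Q$.

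Write $\eta$ for the word $h_0h_1^{-1}$. The relations are as follows.

| | Relation | Range | Alphabet of $W$ |
|---|---|---|---|
| (R1) | $tzt^{-1}=W_z$ | $z\in U\cup V\cup\{\eta\}$ | $\{a,b\}$ |
| (R2) | $xzx^{-1}=W_{x,z}$ | $x\in X,\ z\in U\cup V$ | $U$ |
| (R3) | $yzy^{-1}=W_{y,z}$ | $y\in Y,\ z\in V$ | $V$ |
| (R4) | $yxy^{-1}x^{-1}=W_{x,y}$ | $x\in X,\ y\in Y$ | $V$ |
| (R5) | $\alpha\beta q_i\,\tau\,(\alpha'\beta' q'_i)^{-1}=W_{\tau,i}$ | $\tau\in I,\ i\in\{0,1\}$ | $V$ |

In (R5), $\tau$ is the instruction $(\alpha,\beta,q)\to(\alpha',\beta',q')$. We call the left side of a relation its *frame* and the right side its *fuel word*. All fuel words are positive, and they are chosen as follows.

In (R2)–(R5) they have length $K$, except that each $W_{\tau,0}$ has length $2K$. No two-letter subword occurs twice among them. To arrange this, cut them as disjoint subwords from de Bruijn words of order two over $U$ and $V$. This is possible for large $N$, because $O(N)$ letters are needed and $N^2$ are available.

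For (R1), put $\ell=K(2N+1)+1$. Divide the *syllables* $a^jb^{\ell-j}$, for $1\le j<\ell$, into $2N+1$ groups of $K$. Each $W_z$ is the product of one group, and so has length $L=K\ell$.

Finally, put $H=\langle a,b\rangle\le G$.

**Lemma 1.** *The presentation satisfies $C'(1/12)$.*

*Proof.* Each frame is reduced and has length at most 7. It begins and ends with non-fuel letters, and it has no two consecutive fuel letters. In particular, the relators are cyclically reduced.

A *marker* is either a two-letter subword of a fuel word in (R2)–(R5), or a subword $ba^jb$ with $j\ge1$ of a fuel word in (R1). Each marker occurs in exactly one position among the cyclic relators and their inverses. So no piece contains a marker or its inverse.

A piece of a relator meets the fuel word in at most two intervals. In (R2)–(R5), a piece therefore has length at most $7+2<K/12$.

In (R1), any $3\ell$ consecutive letters of the fuel word contain two consecutive complete syllables, and hence a marker. So a piece has length at most $4+6\ell\le10\ell<L/12$. ∎

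Thus $G$ is hyperbolic. Let $\mathcal R$ be the set of cyclic permutations of the relators and their inverses. We use Greendlinger's lemma [LS, Theorem V.4.4] in the following form:

> Every nonempty freely reduced word that is trivial in $G$ contains a prefix $s$ of some $r\in\mathcal R$ with $|s|>\frac34|r|$.

## 3. A complex for the subgroup

We define an infinite directed graph with edges labelled by generators of $G$. Its vertices are:

- a base vertex $o$;
- the pairs $(u,v)\in X^*\times Y^*$;
- vertices $[c,0]$ and $[c,1]$ for each configuration $c$, **identified with each other exactly when $c$ is accepted**.

Its edges are:

- loops labelled $a$ and $b$ at $o$, and a $t$-edge $o\to(\varepsilon,\varepsilon)$;
- an $x$-edge $(u,v)\to(ux,v)$ for each $x\in X$, and a $y$-edge $(u,v)\to(u,vy)$ for each $y\in Y$;
- a loop for each letter of $U$ at every vertex $(u,\varepsilon)$;
- a loop for each letter of $V$ at every vertex $(u,v)$;
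- a $q_i$-edge $(u,v)\to[c,i]$ for each $c=(u,v,q)$ and $i\in\{0,1\}$;
- a $\tau$-edge $[c,i]\to[c',i]$ for each step $c\to c'$ given by $\tau$ and each $i\in\{0,1\}$.

When $c$ and $c'$ are accepted, the two $\tau$-edges in the last item are identified to a single edge.

The graph is *folded*: at each vertex there is at most one incoming and at most one outgoing edge with any given label. For incoming $\tau$-edges, this holds because $\tau$ and $c'$ determine $c$. The other cases are immediate.

Consider a relation, and a vertex that carries the loops of the alphabet of its fuel word. The fuel word labels a closed path at that vertex. By the list of edges, so does the frame. For $z=\eta$ in (R1), this uses $[c_*,0]=[c_*,1]$. For (R5), the frame follows the step given by $\tau$ that is based at the vertex.

For every such relation and vertex, attach a 2-cell along the resulting closed path. Call the complex $Z$. Reading labels defines a homomorphism $\pi_1(Z,o)\to G$.

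**Lemma 2.** *The group $\pi_1(Z,o)$ is free on the loops $a$ and $b$.*

*Proof.* Take the spanning tree consisting of:

- the $t$-edge;
- the $x$-edges leaving the vertices $(u,\varepsilon)$, and all $y$-edges;
- all $q_0$-edges, and the $q_1$-edges of configurations that are not accepted.

Assign a *leading edge* to each 2-cell as follows.

| Stage | Cell | Leading edge |
|---|---|---|
| 1 | (R1) with $z\ne\eta$ | the $z$-loop at $(\varepsilon,\varepsilon)$ |
| 1 | (R1) with $z=\eta$ | the $h_1$-edge of $c_*$ |
| 2 | (R2) at $(u,\varepsilon)$ | the $z$-loop at $(ux,\varepsilon)$ |
| 3 | (R3) at $(u,v)$ | the $z$-loop at $(u,vy)$ |
| 4 | (R4) at $(u,v)$ | the $x$-edge leaving $(u,vy)$ |
| 5 | (R5) for $c\to c'$, with $i=0$ or $c$ not accepted | its $\tau$-edge |
| 6 | (R5) for $c\to c'$, with $i=1$ and $c$ accepted | the $q_1$-edge of $c$ |

This is a bijection from the 2-cells to the non-tree edges other than $a$ and $b$.

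Order these edges by stage. Within stage 2, order them by $|u|$. Within stages 3 and 4, order them by $|v|$. Within stage 6, order them by the number of steps from $c$ to $c_*$. This partial order is well founded.

The boundary of each cell crosses its leading edge exactly once. Every other edge on that boundary is a tree edge, one of $a,b$, or an earlier edge. So in the presentation of $\pi_1(Z,o)$ given by the tree, each generator other than $a,b$ has one relation defining it in terms of earlier generators, and there are no other relations. Well-founded recursion now defines an inverse to the natural map $F(a,b)\to\pi_1(Z,o)$. ∎

**Lemma 3.** *Suppose that a path in $Z$ is labelled by a prefix $s$ of $r\in\mathcal R$, with $|s|>|r|/4$. Then it extends to a closed path labelled $r$ that bounds a 2-cell.*

*Proof.* Since $|s|>7$, some letter of $s$ comes from the fuel word of $r$. The corresponding edge is a loop at a vertex that carries the alphabet of this fuel word. A cell for this relation was attached at that vertex. Align its boundary with the given path at this letter. The two paths agree along all of $s$, because the graph is folded. ∎

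**Lemma 4.** *Let $\gamma$ be an edge path in $Z$, and let $w$ be a geodesic word equal in $G$ to the label of $\gamma$. Then $w$ labels a path in $Z$ that has the same endpoints as $\gamma$ and is homotopic to $\gamma$ relative to them.*

*Proof.* We use induction on $|\gamma|+|w|$. The case where both are empty is trivial. Let $\lambda$ be the label of $\gamma$.

If $\lambda$ is not freely reduced, then $\gamma$ backtracks, because the graph is folded. Remove the backtrack and apply induction. If $\lambda$ and $w$ end in the same letter, remove it from both, apply induction, and restore the last edge.

Otherwise $\lambda w^{-1}$ is nonempty, freely reduced and trivial in $G$. By Greendlinger's lemma it contains a subword $s$ such that $r=ss'\in\mathcal R$ and $|s'|<|r|/4$. Write $s=s_1s_2$, with $s_1$ lying in $\lambda$ and $s_2$ lying in $w^{-1}$. Since $w$ is geodesic, $|s_2|\le|r|/2$. Hence
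$$|s_1|>|r|/4>|s'|.$$
By Lemma 3, the subpath of $\gamma$ labelled $s_1$ extends to a cell boundary labelled $s_1s_2s'$.

If $s_2$ is empty, replace this subpath by the shorter homotopic path labelled $(s')^{-1}$, and apply induction.

If $s_2$ is nonempty, then $s_1$ is a suffix of $\lambda$, and $w=w's_2^{-1}$ with $w'$ geodesic. Replace the final segment $s_1$ of $\gamma$ by the path labelled $(s')^{-1}$ along the cell. The new path is shorter, and its label equals $\lambda s_2=w'$ in $G$. Apply induction to this path and $w'$. Then append the path labelled $s_2^{-1}$ along the cell. ∎

Taking $w$ empty gives the following fact.

> $(*)$ Every path in $Z$ whose label is trivial in $G$ is closed and null-homotopic.

## 4. Membership

For a configuration $c=(u,v,q)$, put
$$g_c=(tuv)\,q_0q_1^{-1}\,(tuv)^{-1}.$$

**Proposition 5.** *The group $H$ is free on $a,b$, and reading labels gives an isomorphism $\pi_1(Z,o)\to H$. Moreover, $g_c\in H$ if and only if $c$ is accepted.*

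*Proof.* The map $\pi_1(Z,o)\to G$ is injective by $(*)$. Lemma 2 then gives the first sentence.

If $c$ is accepted, then $g_c$ labels a closed path at $o$. Hence $g_c\in H$.

Conversely, suppose that $g_c$ equals a word $w$ in $a^{\pm1},b^{\pm1}$. The word
$$(tuv\,q_0)^{-1}\,w\,(tuv\,q_1)$$
is trivial in $G$, and it labels a path from $[c,0]$ to $[c,1]$. This path is closed by $(*)$, so $c$ is accepted. ∎

**Proof of Theorem A.** Take a deterministic Turing machine with undecidable halting problem. Simulate it by a two-stack machine that stores the two halves of the tape, with endmarkers, on its stacks. When the simulation halts, the machine erases the tape and enters $h$. Acceptance is undecidable for this machine. Apply Lemma 1 and Proposition 5. ∎

The complex $Z$ need not be computable, but the presentation of $G$ is computed directly from the instructions.

## 5. Distortion

For an accepted configuration $c$ with computation $c=c_0\to\dots\to c_T=c_*$, define
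$$\operatorname{cost}(c)=\sum_{j=0}^TK^{|c_j|}.$$
Let $\operatorname{Cost}(n)$ be the largest cost of an accepted configuration of size at most $n$.

**Proposition 6.** $\operatorname{Dist}_H^G(n)\simeq 2^n+n\operatorname{Cost}(n)$.

*Proof.* Closing up a path through the spanning tree of Lemma 2 gives an element of $H=F(a,b)$, which we call the *value* of the path. Let $\sigma:H\to\mathbb Z$ be the homomorphism sending $a$ and $b$ to 1. Then $\sigma(g)\le|g|_H$. We first estimate the value of every edge.

*Fuel loops.* By (R1)–(R3) and induction, the value of a fuel loop at $(u,v)$ is a positive word of length $LK^{|u|+|v|}$.

*The $x$-edges.* By (R4) and induction on $|v|$, the value of an $x$-edge leaving $(u,v)$ is a positive word of length
$$L\sum_{j=1}^{|v|}K^{|u|+j}\le2LK^{|u|+|v|}.$$

*The $\tau$-edges.* Consider a step $c\to c'$ given by $\tau$ and based at $(u,v)$. Put $k=|u|+|v|$, so that $|c|-2\le k\le|c|$. Let $P$, $P'$ and $\Omega_i$ be the values of the paths from $(u,v)$ labelled $\alpha\beta$, $\alpha'\beta'$ and $W_{\tau,i}$. Then $P$ and $P'$ have length at most $2LK^k$. The words $\Omega_0$ and $\Omega_1$ are positive, of lengths $2LK^{k+1}$ and $LK^{k+1}$.

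By the cells of stage 5, each $\tau$-edge of this step has value $P^{-1}\Omega_iP'$ for some $i$. This has length at most $4LK^{|c|+1}$.

*The $q_1$-edges.* If $c$ is accepted, its $q_1$-edge has value $g_c^{-1}$. For $c\ne c_*$, the two (R5) cells of the step $c\to c'$ give
$$g_c=(P^{-1}\Omega_0P')\;g_{c'}\;(P^{-1}\Omega_1P')^{-1}.$$
This is the backward allocation of fuel. It implies
$$\sigma(g_c)=\sigma(g_{c'})+LK^{k+1},\qquad |g_c|_H\le|g_{c'}|_H+4LK^{k+1}.$$
Also $g_{c_*}=W_\eta$ is positive of length $L$. Summing along the computation gives
$$\tfrac LK\operatorname{cost}(c)\le\sigma(g_c)\le|g_c|_H\le4LK\operatorname{cost}(c).\tag{1}$$

*Lower bound.* For $y\in Y$ and $z\in V$, the element $ty^nzy^{-n}t^{-1}$ has $H$-length $LK^n$. Next let $c=(u,v,q)$ be accepted, with $|c|\le n$. Then
$$g_c^n=(tuv)(q_0q_1^{-1})^n(tuv)^{-1}$$
has $G$-length at most $4n+2$. By (1), its $H$-length is at least $n\sigma(g_c)\ge n\operatorname{cost}(c)$.

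*Upper bound.* Let $g\in H$ with $|g|_G\le n$. By Lemma 4, a geodesic word for $g$ labels a closed path at $o$. The element $g$ is the product of the values of its edges.

Give the vertices $o$, $(u,v)$ and $[c,i]$ the sizes $0$, $|u|+|v|$ and $|c|$. An edge changes size by at most 2, so every vertex of the path has size at most $2n$. The estimates above give
$$|g|_H\le4LK\,n\,\big(K^{2n}+\operatorname{Cost}(2n)\big).\qquad∎$$

## 6. Prescribing the cost

The function $\operatorname{Cost}$ ranges over all accepted configurations, including malformed ones. We control these by restarting the computation whenever it needs more space. It is important here that $K$ does not depend on the machine.

**Lemma 7.** *Let $p$ be a feasible gauge. There are a two-stack machine, a computable map $w\mapsto c_w$ from $\Sigma^*$ to its configurations, and a constant $D$ with the following properties.*

1. *We have $|c_w|\le|w|+3$, and $c_w$ is accepted if and only if $w\in\operatorname{dom}p$. In that case $\operatorname{cost}(c_w)\ge e^{p(w)}/D$.*
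2. *For all $n$, $\operatorname{Cost}(n)\le De^{p^*(Dn+D)}$.*

*Proof.* From $p(w)$ in unary one can compute, in linear space and polynomial time, an integer $m(w)\ge0$ with
$$|m(w)-p(w)/\ln K|\le2.$$
So there is a deterministic Turing machine $M$, with a one-way infinite tape, that halts exactly on $\operatorname{dom}p$ and leaves $1^{m(w)}$ followed by blanks. For some integer $A\ge1$, it uses at most $A(p(w)+1)$ squares and $A2^{p(w)}$ steps. Put $\rho=20A$.

**The machine.** Regard a configuration $(u,v,q)$ as a tape holding $u$ followed by the reverse of $v$, with the head between them. Moving the head or overwriting a symbol preserves size. Inserting or deleting a symbol changes size by one.

The alphabets $X$ and $Y$ are copies of a single tape alphabet. It consists of endmarkers $\vdash$ and $\dashv$, a filler symbol, and *packets*. A packet holds $\rho$ squares of an input track and $\rho$ squares of a work track. The program has two parts.

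*A round* begins in a state `start`. The machine checks that the tape to its right reads $\vdash$, then one or more packets, then $\dashv$. It also checks that the input track holds a word $w\in\Sigma^*$ followed by blanks. If a check fails, it gets stuck. Otherwise it never again touches anything outside these endmarkers.

It then overwrites the work track with the input track and simulates $M$ on the work track. If $M$ runs off the right end, the machine inserts one blank packet before $\dashv$, returns to the left end, and re-enters `start`. If $M$ halts, the machine begins the finale.

*The finale* moves the head to $\dashv$ and makes three sweeps.

- Moving left, it deletes every packet whose work track is not $1^\rho$.
- Moving right, it replaces each remaining packet by $\rho$ fillers.
- Moving left, it deletes $\dashv$, the fillers and $\vdash$, and enters $h$.

Each phase has its own states, so the order of the phases is enforced whatever the tape contains.

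**Cost before the first visit to `start`.** Let $c$ be any accepted configuration of size at most $n$. Consider its computation up to the first visit to `start`, or the whole computation if there is no such visit.

This part contains at most one packet insertion and at most one expanding sweep. So all sizes in it are at most $\rho(n+2)$. An accepting computation never repeats a configuration. Hence this part costs $2^{O(n+1)}$. This is within the bound in property 2, since $p^*(k)\ge k$ for all $k$.

**Cost of the rounds.** Suppose that the computation visits `start`. At the first visit its size is at most $n+1$. Since it is accepted, the checks succeed and nothing lies outside the endmarkers. So there are at most $n$ packets, and their input word $w$ has length at most $\rho n$. Also $w\in\operatorname{dom}p$, since the finale must be reached.

Put $\mu=p^*(\rho n)$. Then $\mu\ge p(w)$ and $\mu\ge20n$. Each round except the last adds a packet, and the number of packets never exceeds
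$$\max\{n,\lceil A(p(w)+1)/\rho\rceil\}\le\mu/20+1.$$
Each round takes $O(2^\mu)$ steps. Since $K=2^7$ and $1.35<\log_2e$, the total cost of the rounds is
$$O\big((\mu+1)\,2^\mu K^{\mu/20}\big)=O\big((\mu+1)\,2^{1.35\mu}\big)=O(e^\mu).$$
The same bound covers the finale up to the end of its first sweep.

**Cost of the last two sweeps.** At this point $j=\lfloor m(w)/\rho\rfloor$ packets remain. The last two sweeps raise the size to $\rho j+2$ and then lower it to 0. They spend a bounded number of steps at each size, because each replacement raises the size by $\rho-1$. Their cost is therefore within constant factors of $K^{\rho j}$, and hence of $e^{p(w)}$. This proves property 2.

For property 1, let $c_w$ be the `start` configuration with $|w|+1$ packets, input $w$ and a blank work track. It is accepted exactly when $M$ halts on $w$. The last two sweeps give the lower bound on its cost. ∎

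## 7. Proofs of Theorem B and Corollary C

### Theorem B for $\Gamma=F_2$

Apply Section 2 to the machine of Lemma 7. Proposition 6 and Lemma 7 give
$$\operatorname{Dist}_H^G(n)\simeq2^n+n\operatorname{Cost}(n)\simeq ne^{p^*(n)}.$$

By Proposition 5, the map $w\mapsto g_{c_w}$ reduces $\operatorname{dom}p$ to membership in $H$. Conversely, an oracle for $\operatorname{dom}p$ computes $p^*$, and hence an upper bound for the distortion. Membership is then decided by a finite search, using the solution to the word problem in $G$.

### Theorem B for general $\Gamma$

We pass to an amalgam, following the approach of [MO, DR1]. We use three published results.

- A non-elementary hyperbolic group $\Gamma$ has an undistorted, almost malnormal subgroup $J\cong F_2\times E$ with $E$ finite [DGO, Theorems 6.14 and 4.31, Proposition 4.33]. It is hyperbolic relative to any such subgroup [Bo, Theorem 7.11].
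- If $\Gamma$ is hyperbolic relative to $J$, and $J$ embeds in a finitely generated group $B$, then $\Gamma*_JB$ is hyperbolic relative to $B$ [Da, Theorem 0.1(2)].
- If a finitely generated group is hyperbolic relative to a hyperbolic subgroup $B$, then it is hyperbolic and $B$ is undistorted in it [Os, Corollary 2.41, Lemma 5.4].

Take $H\le G$ from the case $\Gamma=F_2$. Put $B=G\times E$, and identify $J$ with $H\times E$. Then $\Lambda=\Gamma*_JB$ is hyperbolic, and $B$ is undistorted in $\Lambda$. We show that $\Lambda$ is the required group.

Since $J$ is undistorted in $\Gamma$, we have $\operatorname{Dist}_\Gamma^\Lambda\succeq\operatorname{Dist}_H^G$.

For the reverse inequality, take a word of length $n$, in generators of $\Gamma$ and $B$, that represents some $g\in\Gamma$. Let $g_0,\dots,g_n$ be the values of its prefixes. Cut the word at every index $i$ with $g_i\in\Gamma$. Segments of length one represent elements of bounded $\Gamma$-length.

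Consider a longer segment, from index $i$ to index $j$. In the Bass–Serre tree, consecutive edges $g_kJ$ and $g_{k+1}J$ share a vertex. For $i<k<j$, the edge $g_kJ$ does not meet the vertex $\Gamma$. So these edges lie in one component of the complement of that vertex. Both $g_iJ$ and $g_jJ$ join the vertex $\Gamma$ to this component, so they are equal. Hence the segment represents an element of $J$.

This element has $B$-length $O(j-i)$, because $B$ is undistorted. By the case $\Gamma=F_2$, its $\Gamma$-length is at most $C(j-i)e^{p^*(Cn)}$ for a constant $C$. Summing over the segments gives $|g|_\Gamma=O(ne^{p^*(Cn)})$, as required.

Finally, $\Gamma\cap G=H$ in $\Lambda$. So $\operatorname{dom}p$ reduces to membership in $\Gamma$. The converse reduction follows from the distortion bound, as before. ∎

### Corollary C

Suppose that a gauge $p$ is computable in space $O(p+1)$. Counting configurations shows that the computation takes time $2^{O(p+1)}$. Hence $Cp$ is feasible for every sufficiently large integer $C$.

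1. Take a Turing machine that halts exactly on a given computably enumerable set. Let $p(w)$ be $|w|$ plus its running time on $w$. This gauge is computable in space $O(p+1)$. Apply Theorem B to $Cp$.

2. Take $p(1^n)=f(n)$, so that $p^*=f$. Since $f(2n)\ge f(n)+n$, we have $ne^{f(n)}\simeq e^{f(n)}$.

3. Apply Theorem B to $Cp$. Superadditivity gives $k\varphi(n)\le\varphi(kn)$ for all positive integers $k$. So constant factors in the exponent, and the factor $n$, do not change the $\simeq$-class. ∎

We check the two examples given after the corollary.

For $2^{T(n)^3}$, let $\theta(w)$ be the length of a shortest accepting computation on $w$, and put $p(w)=\max\{|w|,\theta(w)\}^3$. Searching through computations in order of length computes $p$ in space $O(p+1)$. Since $T(n)\ge n$, we have $p^*=T^3$.

For $2^{n^\beta}$ and $n\ge4$, let $\beta_n$ be $\beta$ truncated to $\lfloor\log_2\log_2n\rfloor$ binary places. Put $p(1^n)=2^{\lceil\beta_n\lceil\log_2n\rceil\rceil}$. This is computable in space $O(p)$ and is within constant factors of $n^\beta$.

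## 8. Proof of Proposition D

Choose a finite generating set of $G$ that contains the generators of $H$. For $g$ in the ball $B_R$ of radius $R$ in $G$, define $\ell_R(g)$ as follows. It is the least length of a fully bracketed word in the generators of $H$ and their inverses that represents $g$, and in which every bracketed subword represents an element of $B_R$. If there is no such word, put $\ell_R(g)=\infty$.

Clearly $\ell_R(g)\ge|g|_H$ for $g\in H$. Dynamic programming and Dehn's algorithm find all values $\ell_R(g)\le m$ in time polynomial in $m$ and $2^R$.

We claim that there is a constant $C$ such that, for $g\in H$,
$$\ell_R(g)=|g|_H\quad\text{whenever}\quad R\ge|g|_G+C\log(2+|g|_H).\tag{2}$$

Let $x_0,\dots,x_m\in G$ be the values of the prefixes of a shortest $H$-word for $g$. Gromov's tree approximation lemma [GH, Chapter 2, Theorem 12] gives points $y_0,\dots,y_m$ in a metric tree such that
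$$d_G(x_i,x_j)-O(\log(2+m))\le d(y_i,y_j)\le d_G(x_i,x_j).$$
Put $r=\max\{|g|_G,2\}$. Suppose that $j\ge i+2$ and $d(y_i,y_j)\le r$. We find $k$ with $i<k<j$ such that $y_k$ is within $r$ of both $y_i$ and $y_j$.

If $d(y_i,y_j)\le r-1$, take $k=i+1$. Otherwise, the piecewise geodesic path through $y_i,\dots,y_j$ has steps of length at most 1 and passes through the midpoint of $[y_i,y_j]$. So some $y_k$ lies within $1/2$ of this midpoint. We have $k\ne i,j$ because $d(y_i,y_j)>1$, and both distances are at most $(r+1)/2\le r$.

Splitting recursively, starting from $(i,j)=(0,m)$, brackets the word so that every bracketed subword has $G$-length at most $r+O(\log(2+m))$. This proves (2).

Given a word $w$ representing $g\in G$, try $m=1,2,4,\dots$ with $R=\lceil|w|+C\log(2+m)\rceil$, until $\ell_R(g)\le m$. By (2), this procedure halts exactly when $g\in H$, and it then returns $|g|_H$. Its running time is polynomial in $2^{|w|}+|g|_H$.

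Let $p(w)$ be the maximum of $|w|$ and a computed integer within 2 of $\ln(1+|g|_H)$. Then $p$ is a gauge computable in time $2^{O(p+1)}$, and $e^{p^*(n)}$ is within constant factors of $\max\{e^n,\operatorname{Dist}_H^G(n)\}$. ∎
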